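\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\wU}{\widetilde{U}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}

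\begin{document}

\title{$F$-rational singularities need not be rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of any characteristic $p>0$, we construct an $F$-rational local ring of dimension $p+2$ which has a resolution of singularities $Y$ with $H^{p+1}(Y,\OO_Y)\neq0$. The construction also shows that rational singularities do not deform in any positive characteristic. In contrast, we prove that $F$-rational threefolds over a perfect field have rational singularities. In particular, the example in characteristic two has the least possible dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m,K)$ be a local ring essentially of finite type over a field, and let $x\in\m$ be a nonzerodivisor. In characteristic zero, Elkik \cite{Elk} proved that $R$ has rational singularities whenever $R/xR$ does. In characteristic $p>0$ the role of rational singularities is played by $F$-rational rings, and these also lift from divisors. If $R/xR$ is $F$-rational, then so is $R$ \cite{HH}. De Stefani and N\'u\~nez-Betancourt \cite{DN} obtained a stronger conclusion for a canonical ideal $I$ of an $S_2$ ring: if $R/I$ is $F$-rational, then $R$ is strongly $F$-regular. The neighboring classes behave worse. Neither $F$-purity nor strong $F$-regularity deforms \cite{Fed,Sin}, and Schwede and Simpson \cite{SS} recently showed the same for $F$-injectivity.

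The analogy between $F$-rational and rational singularities is a theorem for reductions from characteristic zero to large characteristic \cite{Smi,Har,MS}. In a fixed characteristic, Smith \cite{Smi} proved that $F$-rational rings are pseudo-rational in the sense of Lipman and Teissier \cite{LT}. This leaves a basic question. \emph{If $R$ is $F$-rational and $Y\to\Spec R$ is a resolution, is $H^i(Y,\OO_Y)=0$ for all $i>0$?}

The answer is yes for surfaces \cite{LT}. Baudin, Kawakami, and R\"osler \cite{BKR} proved the vanishing for Cohen--Macaulay threefolds of klt type, which include the strongly $F$-regular ones. Versions for $F$-rational singularities with $p$-adic coefficients, up to torsion, are due to Blickle and Esnault \cite{BE} and to Baudin \cite{Bau}. Our main result is that the answer is no in every characteristic.

\begin{theorem}\label{Main}
Let $k$ be an algebraically closed field of characteristic $p>0$. There is an $F$-rational ring $R$ of dimension $d=p+2$, the local ring of a closed point of a variety over $k$, with a resolution $Y\to\Spec R$ such that $H^{d-1}(Y,\OO_Y)\neq0$.
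\end{theorem}

Thus Grauert--Riemenschneider vanishing fails for $F$-rational singularities. It also follows that pseudo-rational singularities need not be rational, contrary to a statement announced in a version of the preprint \cite{Kov}. The rings in Theorem \ref{Main} degenerate to a rational singularity, and this disproves the analogue of Elkik's theorem.

\begin{theorem}\label{Deform}
Let $k$ be as above. There is a local domain $\mathcal R$, essentially of finite type over $k$ and admitting a resolution, and a nonzero element $s$ of its maximal ideal, such that $\mathcal R/s\mathcal R$ has rational singularities and $\mathcal R$ does not.
\end{theorem}

On the other hand, we answer the question positively in dimension three, with no klt hypothesis and no restriction on $p$.

\begin{theorem}\label{Three}
An $F$-rational variety of dimension three over a perfect field of positive characteristic has rational singularities.
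\end{theorem}

Hence four is the least dimension of an $F$-rational variety over a perfect field whose singularities are not rational. Pseudo-rationality is not enough in Theorem \ref{Three} (see Example \ref{Pseudo}).

As in \cite{DN}, we work with a canonical ideal and its $p^{-1}$-linear trace map. Instead of dividing by this ideal, we add a general element of it to the equation of a hypersurface in a toric variety. This forces $F$-rationality and leaves the terms of lower degree free. We choose those terms using two curves in a torus that are tangent to order $p$. Tangencies peculiar to characteristic $p$ were used by Cascini and Tanaka \cite{CT} to violate Kawamata--Viehweg vanishing. Theorem \ref{Three} is proved by comparing two estimates for the length of a Witt vector cohomology group.

Throughout, $k$ is a perfect field of characteristic $p>0$, and rings and schemes are essentially of finite type over $k$.

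\section{Preliminaries}

\subsection{Canonical modules and rational singularities}
A \emph{resolution} is a proper birational morphism from a regular scheme.

\begin{definition}
Let $R$ be a Cohen--Macaulay normal local domain with a resolution $Y\to\Spec R$. Then $R$ has \emph{rational singularities} if $H^i(Y,\OO_Y)=0$ for all $i>0$. It is \emph{pseudo-rational} if $H^0(Y,\omega_Y)=\omega_R$.
\end{definition}

Neither condition depends on $Y$ \cite{CR,LT}, and they agree in dimension two \cite{LT}.

\begin{remark}\label{Duality}
By Grothendieck duality, $R$ has rational singularities if and only if it is pseudo-rational and $H^i(Y,\omega_Y)=0$ for all $i>0$.
\end{remark}

\begin{lemma}\label{Polar}
Let $(R,\m,K)$ be a local domain of dimension $d\geq2$ with a resolution $\pi\colon Y\to\Spec R$. Let $\eta$ be a rational section of $\omega_Y$, and let $\Delta$ be its divisor of poles on some open subset of $Y$. Suppose that $\Delta$ is nonzero, closed in $Y$, and supported on $\pi^{-1}(\m)$. Then $H^{d-1}(Y,\OO_Y)\neq0$.
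\end{lemma}

\begin{proof}
The scheme $\Delta$ is Gorenstein of dimension $d-1$ and proper over an Artinian ring. The form $\eta$ gives a nonzero section of its dualizing sheaf $\omega_Y(\Delta)|_\Delta$, so $H^{d-1}(\Delta,\OO_\Delta)\neq0$. The fibers of $\pi$ have dimension at most $d-1$, so $H^{d-1}(Y,\OO_Y)$ surjects onto this group.
\end{proof}

\subsection{Methods in positive characteristic}
A local ring $(R,\m,K)$ of dimension $d$ is \emph{$F$-rational} if it is Cohen--Macaulay and $H^d_\m(R)$ has no nonzero proper submodule stable under Frobenius. Such a ring is a normal domain, and it is pseudo-rational \cite{Smi}. The property localizes, ascends along smooth maps, and descends along faithfully flat maps \cite{HH,Vel}.

Let $\Phi\colon\omega_R\to\omega_R$ be the trace map, that is, the $p^{-1}$-linear map dual to Frobenius. If $R$ is reduced and Cohen--Macaulay, there is a smallest $\Phi$-stable submodule $\tau(\omega_R)$ that agrees with $\omega_R$ at the minimal primes. It commutes with localization, and $R$ is $F$-rational if and only if $\tau(\omega_R)=\omega_R$ (see \cite{ST}).

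\begin{remark}\label{Toric}
A normal affine semigroup ring $S$ over $k$ is $F$-rational. The monomials in the interior of its cone span a canonical ideal $I_S$, which is identified with $\omega_S$ by multiplying by the invariant volume form of the torus. The trace map sends $cx^a$ to $c^{1/p}x^{a/p}$ if $a/p$ is a lattice point, and to zero otherwise. For $0\neq h\in S$, the canonical module of $S/hS$ is $I_S/hI_S$, and its trace map is induced by $\Phi(h^{p-1}\cdot{-})$.
\end{remark}

We also need Witt vectors. Let $Y$ be regular and integral with function field $L$, and let $D$ be a $\mathbb Q$-divisor. Following Tanaka \cite{Tan}, we let $W_n\OO_Y(D)$ be the subsheaf of $W_n(L)$ of vectors $(a_0,\ldots,a_{n-1})$ with $a_j\in\OO_Y(\lfloor p^jD\rfloor)$. It is a sheaf of $W(k)$-modules, with a filtration whose factors are the sheaves $\OO_Y(\lfloor p^jD\rfloor)$ for $0\leq j<n$. We write $\ell$ for length over $W(k)$. Since $k$ is perfect, $\ell$ is additive on exact sequences involving the semilinear maps $F$ and $V$. Serre \cite{Ser} introduced the additive map
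\[
\sigma_n\colon W_n(L)\to\Omega^1_{L/k},\qquad
\sigma_n(a_0,\ldots,a_{n-1})=\sum_j a_j^{p^{n-1-j}-1}\,da_j .
\]
Its kernel is $FW_n(L)$. The form $\sigma_n(a)$ is closed, and the Cartier operator sends it to $\sigma_{n-1}(a_0,\ldots,a_{n-2})$.

\section{Canonical ideals and non-rational singularities}

In this section $k$ is algebraically closed. We begin with the normal semigroup ring
\[
A=k\bigl[\,x^iy^jt^n \;:\; 0\leq j\leq 2n,\quad 0\leq pi-j+n\leq pn\,\bigr],
\]
where $(i,j,n)\in\mathbb Z^3$. It has dimension three and is graded by $n$. Let $\n$ be its homogeneous maximal ideal, let $I=I_A$ be its canonical ideal, and let $\fb$ be the ideal generated by $A_{p+1}$.

\begin{lemma}\label{Deep}
Every monomial $\nu\in I$ has degree at least two and satisfies $\nu^p\in\n\fb$.
\end{lemma}

\begin{proof}
An interior point with $n=1$ would have $j=1$ and $0<pi<p$, which is impossible.

Put $l=pi-j+n$. The monomials of $A_n$ correspond to the pairs of integers $(j,l)$ in $[0,2n]\times[0,pn]$ with $l\equiv n-j \pmod p$. For $\nu$ we have $n\geq2$ and $1\leq l\leq pn-1$. Let $N=pn-p-1\geq1$. To factor $\nu^p$ into monomials of degrees $p+1$ and $N$, we need integers
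\[
j'\in[0,2p+2]\cap[pj-2N,pj],\qquad l'\in[0,p^2+p]\cap[pl-pN,pl]
\]
with $l'\equiv p+1-j'\pmod p$. The first intersection is nonempty. The second has length at least $p$, because $pl\geq p$ and $pl-pN\leq p^2$. So it contains every residue class.
\end{proof}

Consider the elements
\[
f_0=x^{-1}(1-x)^p(1-xy^p)^2,\qquad f=t^pf_0 .
\]
The exponents of $f$ are $(\alpha+\beta-1,p\beta,p)$ with $\alpha\in\{0,p\}$ and $0\leq\beta\leq2$, so $f\in A_p$. The subtori $\Gamma_1=\{x=1\}$ and $\Gamma_2=\{xy^p=1\}$ of $\Gm^2$ meet only at $P=(1,1)$. They have contact of order $p$ there, since $1-xy^p=(1-x)+x(1-y)^p$. After $p$ point blowups their total transform has simple normal crossings. The last exceptional curve gives the monomial valuation $w$ with $w(1-x)=p$ and $w(1-y)=1$. Writing $a(\cdot)$ for the log discrepancy over $\Gm^2$, we have
\begin{equation}\label{Tangent}
a(w)=p+1,\qquad w(f_0)=p(p+2).
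\end{equation}

The monomials of $A_{p+1}$ are the lattice points of a lattice polygon. Hence they embed a projective toric surface $T\supseteq\Gm^2$ in projective space. By Bertini's theorem, we may fix $g\in A_{p+1}$ whose zero curve $C\subseteq T$ is transverse to every torus orbit and to $\Gamma_1$ and $\Gamma_2$, and avoids $P$ and the finite sets $\overline\Gamma_i\smallsetminus\Gamma_i$.

Let $S=A[z_1,\ldots,z_{p-1},u]$ and $U=\Spec S$. This is a toric variety of dimension $p+3$, with torus $\TT$ and fixed point $o$. Put $m=p^2(p+1)$. For $s\in k$, define
\begin{gather*}
h_0=u^mz_1,\qquad h_i=z_i^{p-1}z_{i+1}\ \ (1\leq i\leq p-2),\qquad h_{p-1}=z_{p-1}^p,\\
h_p=suf,\qquad h_{p+1}=g.
\end{gather*}
Let $\nu_1,\ldots,\nu_r$ be the minimal monomial generators of $I$, and let $\mu_j=z_1\cdots z_{p-1}\nu_j$. Then $u\mu_1,\ldots,u\mu_r$ minimally generate $I_S$. For $b_1,\ldots,b_r\in k$, set
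\[
h=h_0+\cdots+h_{p+1}+\sum_{j=1}^r b_j\mu_j,\qquad R_s=\OO_{U,o}/(h).
\]
The ring $R_s$ is Cohen--Macaulay of dimension $p+2$. For instance, when $p=2$ the equation is $z^2+(u^{12}+\sum b_j\nu_j)z+suf+g=0$.

We choose the $b_j$ by the following lemma. It is a version of the generic invertibility of the Hasse--Witt matrix (compare \cite{AS}). Note that $\psi=h|_{u=0}$ does not depend on $s$.

\begin{lemma}\label{HW}
Let $M_{ij}$ be the coefficient of $\mu_i^p$ in $\psi^{p-1}\mu_j$. For general $(b_1,\ldots,b_r)$, the matrix $(M_{ij})$ is invertible.
\end{lemma}

\begin{proof}
Each entry is a polynomial of degree at most $p-1$ in the $b_j$. It suffices to show that the part of the determinant of degree $r(p-1)$ is nonzero, so we may replace $\psi$ by $\sum b_j\mu_j$. Let $e_j$ be the exponent vector of $\mu_j$, and give $b_j$ the weight $\|e_j\|^2$, using the Euclidean norm. If $b_{l_1}\cdots b_{l_{p-1}}$ occurs in $M_{ij}$, then $pe_i=e_j+e_{l_1}+\cdots+e_{l_{p-1}}$. By strict convexity, its weight is at least $p\|e_i\|^2-\|e_j\|^2$, with equality only if all the indices are equal. Therefore $\prod_i b_i^{p-1}$ is the only term of least weight in the determinant, and its coefficient is $1$.
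\end{proof}

We fix such $b_j$ from now on, and we record two properties of the $h_i$.

\begin{remark}\label{Terms}
\begin{enumerate}[(1)]
\item Each $h_i$ is homogeneous in each of $t,z_1,\ldots,z_{p-1},u$, and the $p+2$ multidegrees are affinely independent modulo $p$. Indeed, the multidegree of $h_{p-1}$ is zero modulo $p$. The $z$-degrees of $h_0,\ldots,h_{p-2}$ form a basis of $\mathbb F_p^{p-1}$. Finally, $h_p$ and $h_{p+1}$ have $z$-degree zero, and their $(t,u)$-degrees are $(0,1)$ and $(1,0)$ modulo $p$.
\item For rational $0\leq\varepsilon<1$ there are positive rational numbers $c_1,\ldots,c_{p-1}$ with
\[
z_1^\varepsilon\, h_1^{c_1}\cdots h_{p-1}^{c_{p-1}}=z_1\cdots z_{p-1},\qquad c_1+\cdots+c_{p-1}=\frac{p-1-\varepsilon}{p}.
\]
They are found successively from the exponents of $z_1,z_2,\ldots$, and their sum is found from the total degree.
\end{enumerate}
\end{remark}

We now resolve $R_s$, following the method for nondegenerate hypersurfaces \cite{Kho}. Choose a projective toric resolution $Z\to\Spec A$ on which $\fb$ is invertible and the characters $x$ and $xy^p$ extend to morphisms to $\mathbb P^1$. Then $Z$ maps to $T$. The open set where both characters are units is $\Gm^2\times\Af^1_t$. Both characters are primitive, so the divisors $\{x=1\}$ and $\{xy^p=1\}$ of $Z$ are smooth and transverse to the toric strata. They meet only along the closed curve $\{P\}\times\Af^1_t$. Perform the $p$ blowups described above along this curve, and take the product with $\Af^p_{z,u}$. We obtain a smooth variety over $U$ with a simple normal crossings boundary, namely the total transform of the toric boundary and of these two divisors.

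On this variety the ideal
\[
\fa=(h_0,\ldots,h_p)+\fb S
\]
is locally generated by monomials in the equations of the boundary. After a projective toroidal modification \cite{KKMS}, we get a smooth variety $\wU\to U$ with simple normal crossings boundary $B$, such that $\fa\OO_{\wU}=\OO_{\wU}(-D)$ for a divisor $D$ supported on $B$. We may arrange that any given divisorial valuation that is monomial in the boundary appears as a component of $B$. If $s=0$, we omit the two divisors and the $p$ blowups, so that $(\wU,B)$ is toric.

We call a vector field \emph{logarithmic} if it is regular and tangent to the boundary. Such fields lift along toroidal modifications. We view the elements of $\Lie\TT$ as derivations of $S$.

\begin{lemma}\label{Smooth}
We have $\Div(h)=D+\wX$ with $\wX$ effective. Let $Y=\wX\times_U\Spec\OO_{U,o}$. For every $q\in Y$ there is $\theta\in\Lie\TT$, logarithmic near $q$, such that $\theta(h)$ generates $\fa\OO_{\wU,q}$. In particular, $Y$ is regular and transverse to the strata of $B$.
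\end{lemma}

\begin{proof}
Let $\gamma$ be a local generator of $\fa\OO_{\wU}$. By Remark \ref{Terms}(2) with $\varepsilon=0$, for sufficiently divisible $N$ we have
\[
(\mu_j/\gamma)^N=(\nu_j^p/\gamma)^{N/p}\prod_{i=1}^{p-1}(h_i/\gamma)^{Nc_i}.
\]
By Lemma \ref{Deep} and normality, $\mu_j/\gamma$ is regular and vanishes on the fiber over $o$. In particular, $\wX$ is effective.

The assertion about $q$ is an open condition, so by properness we may assume that $q$ is a closed point over $o$. For $\theta\in\Lie\TT$, the element $\theta(\mu_j)$ is a scalar multiple of $\mu_j$. So the $\mu_j$ contribute nothing to the values of $h/\gamma$ and $\theta(h)/\gamma$ at $q$. Thus the values at $q$ of $h_0/\gamma,\ldots,h_{p+1}/\gamma$ add up to zero.

Suppose that these values are not all zero. By Remark \ref{Terms}(1), one of the logarithmic fields $t\partial_t$, $z_i\partial_{z_i}$, $u\partial_u$ has the required property.

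Suppose that they are all zero. Then $\gamma$ generates $\fb\OO_{\wU,q}$, and $g/\gamma$ is, up to a unit, the pullback of a local equation of $C$. So the image $\bar q\in T$ of $q$ lies on $C$. In particular $\bar q\neq P$, and $\bar q$ lies on $\overline\Gamma_i$ only if it lies on $\Gamma_i$. By the choice of $g$, there is $\theta\in\Lie\Gm^2$ which is transverse to $C$ at $\bar q$, and which lies in $\Lie\Gamma_i$ if $\bar q\in\Gamma_i$. It is logarithmic near $q$, so $\theta(h_i)\in h_i\OO_{\wU,q}$ for $i\leq p$, while $\theta(g)/\gamma$ is a unit. Hence $\theta(h)/\gamma$ is a unit.

In both cases $\theta(h/\gamma)$ is a unit at $q$, which gives the last statement.
\end{proof}

The last step of the next proof is the argument of Fedder and Watanabe \cite{FW}.

\begin{proposition}\label{Frational}
For every $s\in k$, the ring $R_s$ is $F$-rational, and $Y\to\Spec R_s$ is a resolution.
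\end{proposition}

\begin{proof}
Write $R=R_s$ and $X=V(h)\subseteq U$. We first show that $R_\fq$ is $F$-rational for every prime $\fq$ not containing $u$.

If $\fa\not\subseteq\fq$, then $\fq$ is in the image of $Y$, and Lemma \ref{Smooth} gives $\theta\in\Lie\TT$ with $\theta(h)\notin\fq$. By the Jacobian criterion, the hypersurface $\{(\lambda,q):h(\lambda q)=0\}\subseteq\TT\times U$ is smooth over $U$ at $(1,\fq)$. It is isomorphic to $\TT\times X$. Since $U$ is $F$-rational, so is $R_\fq$. If $\fa\subseteq\fq$, then $\fq$ contains $z_1$, and it contains every $\nu_j$ by Lemma \ref{Deep}. So $\partial h/\partial z_1\equiv u^m\not\equiv0$ modulo $\fq$. The same argument applies with the group of translations of $z_1$ in place of $\TT$.

Since $\psi\neq0$, the element $u$ is a nonzerodivisor on $R$. Therefore $R$ is reduced, and $u^N\omega_R\subseteq\tau(\omega_R)$ for some $N$. By Remark \ref{Toric}, the trace map $\Phi$ of $R$ satisfies
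\[
\Phi(u^{p-1}\cdot u\mu_j)\equiv\sum_i M_{ij}^{1/p}\,u\mu_i \pmod{\m\omega_R}.
\]
Lemma \ref{HW} and Nakayama's lemma give $\Phi(u^{p-1}\omega_R)=\omega_R$. Iterating, for $e\gg0$ we obtain
\[
\omega_R=\Phi^e(u^{p^e-1}\omega_R)\subseteq\tau(\omega_R).
\]
So $R$ is $F$-rational, and in particular it is a domain.

By transversality, every component of $Y$ meets $\wU\smallsetminus B$, which is an open subset of $U$. The image of $Y$ contains the generic point of $\Spec R$, because $\fa$ has height at least two. Thus $Y\to\Spec R$ is birational.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{Main}]
Let $s\neq0$. By Proposition \ref{Frational}, it remains to show that $H^{p+1}(Y,\OO_Y)\neq0$. Let
\[
U_0=\Gm^2\times\Af^1_t\times\Af^p_{z,u},
\]
and let $\wU_0\subseteq\wU$ be its preimage. Then $\wU_0\to U_0$ is proper, and the point $q_0=(P,0,0)\in U_0$ maps to $o$. On $U_0$ the ideal $\fa$ is generated by $h_0,\ldots,h_p,t^{p+1}$. Let $\eta$ be the residue along $Y$ of
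\[
\Theta=\frac{dx\wedge dy\wedge dt\wedge dz_1\wedge\cdots\wedge dz_{p-1}\wedge du}{h}.
\]
We show that on $\wU_0$ the form $\eta$ has a pole, and that all its poles lie over $q_0$. Lemma \ref{Polar} then finishes the proof.

Let $E$ be a component of $B$ that meets $\wU_0$, and let $v=\ord_E$. Let $a(v)$ be the log discrepancy of the restriction of $v$ to $k(x,y)$, taken to be zero if this restriction is trivial. Since $v$ is monomial in the boundary,
\[
\delta(v):=1+\ord_E\Theta=a(v)+v(tz_1\cdots z_{p-1}u)-v(\fa).
\]
By Lemma \ref{Smooth}, the poles of $\eta$ on $\wU_0$ are the divisors $E\cap Y$ with $\delta(v)\leq0$.

Set
\[
c_0=\frac{p-1}{(p+1)(p^3-p+1)},\qquad c_p=\frac{p^2-p+1}{p^3-p+1},\qquad c_{p+1}=(p-1)c_0,
\]
and take $c_1,\ldots,c_{p-1}$ from Remark \ref{Terms}(2) with $\varepsilon=c_0$. These numbers are positive, and they satisfy
\[
mc_0+c_p=1,\qquad pc_p+(p+1)c_{p+1}=1,\qquad c_0+\cdots+c_{p+1}=1.
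\]
Moreover $1-pc_p=(p-1)^2/(p^3-p+1)$ lies strictly between $0$ and $1/(p+2)$, so
\begin{equation}\label{Window}
\frac{p+1}{p(p+2)}<c_p<\frac1p .
\end{equation}
The average of $v(h_0),\ldots,v(h_p),v(t^{p+1})$ with the weights $c_i$ is $v(tz_1\cdots z_{p-1}u)+c_pv(f_0)$. Hence
\begin{equation}\label{Estimate}
\delta(v)\geq a(v)-c_p\,v(f_0).
\end{equation}
Equality holds exactly when the $p+2$ generators have a common value $\lambda$, that is, when
\begin{equation}\label{Equality}
v(z_i)=\frac\lambda p,\qquad v(t)=\frac{\lambda}{p+1},\qquad v(u)=\frac{(p-1)\lambda}{pm},\qquad v(f_0)=v(t)-v(u).
\end{equation}
In that case $\lambda>0$, because $v$ is nontrivial, and so $v(f_0)>0$.

Suppose that $E$ does not lie over $q_0$. There are three cases.
\begin{enumerate}[(1)]
\item The restriction of $v$ to $k(x,y)$ is trivial. Then \eqref{Estimate} is strict, so $\delta(v)>0$.
\item The restriction is a positive multiple of $\ord_{\Gamma_i}$. Then $v(f_0)\leq p\,a(v)$, so $\delta(v)>0$ by \eqref{Window} and \eqref{Estimate}.
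\item The restriction is centered at $P$, and one of $t,z_1,\ldots,z_{p-1},u$ has value zero. From the generators $t^{p+1},h_0,\ldots,h_{p-1}$ we see that $v(\fa)\leq\max_iv(z_i)$. So $\delta(v)\geq a(v)>0$.
\end{enumerate}
Thus all the poles lie over $q_0$.

Finally, let $v$ be the monomial valuation that satisfies \eqref{Equality} and restricts to a positive multiple of $w$, normalized to have value group $\mathbb Z$. We may assume that $v=\ord_E$ for a component $E$ of $B$. By \eqref{Tangent} and \eqref{Window}, $\delta(v)=a(v)-c_pv(f_0)<0$. It remains to see that $E$ meets $Y$. The divisor $E$ lies over $q_0$, so it is proper. Both $h_0$ and $h_1$ restrict to nonzero sections of $\OO_E(-D)$, and their ratio is not constant, because $v$ is monomial. So $\OO_E(-D)$ is not trivial, and the section given by $h$ has a zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Deform}]
We first show that $R_0$ has rational singularities. For $s=0$ the variety $\wU$ is toric, and $\omega_{\wU}=\OO_{\wU}(-B)$. We recall why
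\[
H^i(\wU,\omega_{\wU}\otimes\mathcal L)=0\quad\text{for } i>0
\]
when $\mathcal L$ is a globally generated line bundle. Since $\wU$ is projective over $U$, there is a toric divisor $B'\geq B$ with $-B'$ ample. If $p^e$ is at least every coefficient of $B'$, then $\OO_{\wU}(-B)\otimes\mathcal L$ is the direct summand of $F^e_*(\OO_{\wU}(-B')\otimes\mathcal L^{p^e})$ spanned by the characters divisible by $p^e$. The latter sheaf has no higher cohomology by Demazure vanishing \cite[Theorem 9.2.3]{CLS}.

Since $\wX\sim-D$, adjunction gives an exact sequence
\[
0\to\omega_{\wU}\to\omega_{\wU}(-D)\to\omega_{\wX}\to0 .
\]
As $\OO_{\wU}(-D)$ is globally generated, $H^i(Y,\omega_Y)=0$ for $i>0$. By Proposition \ref{Frational} and Remark \ref{Duality}, $R_0$ has rational singularities.

Now regard $s$ as a variable, and let $\mathcal R$ be the local ring of $S[s]/(h)$ at $(o,0)$. Then $\mathcal R/s\mathcal R=R_0$. Replace $U$ by $U\times\Af^1_s$, and include $\{s=0\}$ in the boundary. The proofs of Lemma \ref{Smooth} and Proposition \ref{Frational} apply without change. So $\mathcal R$ is an $F$-rational domain with a resolution $Y$. Localizing at the generic point of $\{o\}\times\Af^1_s$ gives the ring $R_s$ and its resolution over the field $k(s)$, in which $s$ is a nonzero constant. The computation in the proof of Theorem \ref{Main} is valid over this field. Hence $H^{p+1}(Y,\OO_Y)\neq0$.
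\end{proof}

\begin{remark}
In the flat family $\{R_s\}_{s\in k}$, only the member $R_0$ has rational singularities. So having rational singularities is not an open condition on the fibers of a family.
\end{remark}

\section{Witt vectors and $F$-rational threefolds}

We prepare the proof of Theorem \ref{Three} with two lemmas. The first is a logarithmic form of Serre's exact sequence. A version of it is used in the theory of quasi-$F$-splittings \cite{KTTWYY}, and we include a proof of the form we need.

\begin{lemma}\label{Serre}
Let $Y$ be an integral scheme obtained by localization from a smooth variety over $k$, with function field $L$. Let $G$ be a divisor with simple normal crossings support, and let $D$ be a $\mathbb Q$-divisor supported on $G$. Put $\Omega=\Omega^1_Y(\log G_{\rm red})(\lfloor p^nD\rfloor)$. Then there is an exact sequence
\[
0\to W_n\OO_Y(D)\xrightarrow{\ F\ }W_n\OO_Y(pD)\xrightarrow{\ \sigma_n\ }\Omega\cap\sigma_n(W_n(L))\to0 .
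\]
\end{lemma}

\begin{proof}
The formula for $\sigma_n$ shows that it maps $W_n\OO_Y(pD)$ into $\Omega$. Its kernel on this sheaf is $FW_n(L)\cap W_n\OO_Y(pD)=FW_n\OO_Y(D)$.

For surjectivity, we work on an affine open set with \'etale coordinates $t_1,\ldots,t_d$ in which $G$ is defined by a monomial. Every $b\in L$ is uniquely a sum $\sum_\alpha b_\alpha^pt^\alpha$ with $0\leq\alpha_i<p$. The projections onto the summands are polynomials in the operators $\theta_i=t_i\partial_{t_i}$, so they preserve every fractional ideal generated by a monomial. The Cartier operator sends a closed form $\sum f_i\,dt_i/t_i$ to $\sum(f_i)_0\,dt_i/t_i$. Therefore it sends closed forms in $\Omega$ into $\Omega^1_Y(\log G_{\rm red})(\lfloor p^{n-1}D\rfloor)$.

Suppose that $a\in W_n(L)$ and $\sigma_n(a)\in\Omega$. Apply the Cartier operator and use induction on $n$. After subtracting elements of $W_n\OO_Y(pD)$ and of $FW_n(L)$, we may assume that $a=V^{n-1}b$. Then $db\in\Omega$, so $\theta_i(b)\in\OO_Y(\lfloor p^nD\rfloor)$ for all $i$. Taking components, we get $b_\alpha^pt^\alpha\in\OO_Y(\lfloor p^nD\rfloor)$ for all $\alpha\neq0$. Thus $V^{n-1}(b-b_0^p)$ lies in $W_n\OO_Y(pD)$ and maps to $db$.
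\end{proof}

Let $(R,\m,K)$ be the local ring of a closed point of a normal threefold over $k$. By resolution and embedded resolution in dimension three \cite{CP}, there are a projective resolution $\pi\colon Y\to\Spec R$ and an effective divisor $G$ with simple normal crossings support such that $-G$ is ample. To obtain $G$, write a projective resolution as the blowup of an ideal, and resolve the resulting divisor by further blowups. Let $E=\pi^{-1}(\m)$.

\begin{lemma}\label{Bounded}
We have $H^1_E(Y,\OO_Y)=0$, and $\ell\bigl(H^2_E(Y,W_n\OO_Y)\bigr)$ is bounded independently of $n$.
\end{lemma}

\begin{proof}
For a vector bundle $\mathcal F$ on $Y$, the module $H^j_E(Y,\mathcal F)$ is the Matlis dual of $H^{3-j}(Y,\mathcal F^\vee\otimes\omega_Y)$. The fibers of $\pi$ other than $E$ have dimension at most one, so $H^1_E(Y,\mathcal F)$ has finite length. By Serre vanishing, $H^j_E(Y,\mathcal F(NG))=0$ for $j\leq2$ and $N\gg0$.

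Fix $c$ such that $p^c$ exceeds all coefficients of $G$. For $i\geq0$, put
\[
\Omega_i=\Omega^1_Y(\log G_{\rm red})(\lfloor p^{i-c}G\rfloor),\qquad \mathcal W_i=W_n\OO_Y(p^{i-n-c}G).
\]
The number $\beta=\sum_{i\geq0}\ell(H^1_E(Y,\Omega_i))$ is finite and does not depend on $n$. We have $\mathcal W_0=W_n\OO_Y$. For $i\gg0$, the filtration of $\mathcal W_i$ shows that $H^1_E(Y,\mathcal W_i)=H^2_E(Y,\mathcal W_i)=0$.

Lemma \ref{Serre} gives exact sequences
\[
0\to\mathcal W_i\xrightarrow{\ F\ }\mathcal W_{i+1}\to\mathcal B_i\to0,\qquad \mathcal B_i=\Omega_i\cap\sigma_n(W_n(L)).
\]
Both $\mathcal B_i$ and $\Omega_i/\mathcal B_i$ are subsheaves of constant sheaves, so they have no sections supported on $E$. It follows that $H^1_E(Y,\mathcal W_i)$ injects into $H^1_E(Y,\mathcal W_{i+1})$, which for $n=1$ proves the first claim. It also follows that $H^1_E(Y,\mathcal B_i)$ injects into $H^1_E(Y,\Omega_i)$. Hence
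\[
\ell\bigl(H^2_E(Y,\mathcal W_i)\bigr)\leq\ell\bigl(H^2_E(Y,\mathcal W_{i+1})\bigr)+\ell\bigl(H^1_E(Y,\Omega_i)\bigr).
\]
Summing over $i$, we get $\ell(H^2_E(Y,W_n\OO_Y))\leq\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Three}]
It suffices to treat an $F$-rational local ring $R$ as above. Let $X^\circ$ be its punctured spectrum, and let $Y^\circ=Y\smallsetminus E$. The local rings of $X^\circ$ are pseudo-rational of dimension at most two, so they have rational singularities. Hence $H^i(Y,\OO_Y)$ has finite length for $i>0$, and
\[
H^1(Y^\circ,\OO_Y)=H^2_\m(R)=0,\qquad H^2(Y^\circ,\OO_Y)=H^3_\m(R).
\]
The first equality and Lemma \ref{Bounded} give $H^1(Y,\OO_Y)=0$. Also $H^3(Y,\OO_Y)=0$, since the fibers have dimension at most two. Thus, for $Y'=Y$ and for $Y'=Y^\circ$, we have $H^1(Y',W_n\OO_Y)=0$ for all $n$, and the sequences
\begin{equation}\label{WittSeq}
0\to H^2(Y',\OO_Y)\xrightarrow{V^{n-1}}H^2(Y',W_n\OO_Y)\to H^2(Y',W_{n-1}\OO_Y)\to0
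\end{equation}
are exact. In particular, $\ell(H^2(Y,W_n\OO_Y))=n\,\ell(H^2(Y,\OO_Y))$.

We claim that the restriction $H^2(Y,W_n\OO_Y)\to H^2(Y^\circ,W_n\OO_Y)$ is zero. By induction on $n$ and \eqref{WittSeq}, its image is $V^{n-1}N$ for a finite-dimensional $k$-subspace $N\subseteq H^3_\m(R)$. Since $FV=VF$, the space $N$ is stable under Frobenius. Then $RN$ is a Frobenius stable submodule of finite length, so it is proper. As $R$ is $F$-rational, $N=0$, which proves the claim.

Therefore $H^2_E(Y,W_n\OO_Y)$ surjects onto $H^2(Y,W_n\OO_Y)$. By Lemma \ref{Bounded}, the numbers $n\,\ell(H^2(Y,\OO_Y))$ are bounded. We conclude that $H^2(Y,\OO_Y)=0$.
\end{proof}

We close with a pseudo-rational threefold whose singularities are not rational.

\begin{example}\label{Pseudo}
Let $k$ be algebraically closed of characteristic $5$. Let $A\subseteq k[x_1,x_2,x_3]$ be spanned by the monomials $x_1^{i_1}x_2^{i_2}x_3^{i_3}$ with $i_1+2i_2+3i_3\equiv0\pmod5$. Every monomial $\nu\in I_A$ has degree at least five. Put
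\[
f=x_1^5+x_2^5+x_3^5,\qquad g=x_2^8x_3^3,\qquad h=z^4+f+g,
\]
and let $R$ be the local ring of $A[z]/(h)$ at the origin. It is Cohen--Macaulay of dimension three.

The torus of $\Spec A$ has coordinates $t=x_1^2/x_2$, $\chi=x_1^5/x_2^5$, and $\xi=x_1x_3/x_2^2$. We have
\[
f=x_2^5\chi^{-1}f_0,\qquad f_0=(\chi-2)^2+(\xi+1)^5 .
\]
The curve $f_0=0$ in $\Gm^2$ has a single singular point $P$, a cusp of log canonical threshold $7/10$. The edges of its Newton triangle are primitive. So on a toric resolution of $\Spec A$ on which $(x_1^5,x_2^5,x_3^5)$ is invertible, the strict transform of $f=0$ is transverse to the strata away from $\{P\}\times\Af^1_t$. We resolve the cusp and construct $(\wU,B)$ and $Y$ as in Section 3, using $\fa=(z^4,f,g)$. The $(t,z)$-degrees $(0,4)$, $(5,0)$, $(11,0)$ are affinely independent modulo $5$. As in the first case of the proof of Lemma \ref{Smooth}, $Y$ is regular and transverse to the strata of $B$.

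Let $\Theta_0$ be the invariant volume form of the torus of $\Spec A[z]$. For a component of $B$ with valuation $v$, let $a(v)$ be one plus the order of $\Theta_0$ along it. The module $\omega_R$ is generated by the residues of the forms $\nu z\Theta_0/h$. These are regular on $Y$ provided that
\begin{equation}\label{Regular}
v(\fa)<a(v)+v(\nu)+v(z)
\end{equation}
for all such $v$. Suppose that $v$ does not lie over $P$. Then $v(f)=a(v)+\min_iv(x_i^5)\leq a(v)+v(\nu)$. If $v(f)>0$, then \eqref{Regular} follows from $v(\fa)\leq v(z)+\frac34v(f)$. If $v(f)=0$, its left side is zero and its right side is positive. If $v$ lies over $P$, then \eqref{Regular} follows from $a(v)\geq\frac7{10}v(f_0)>0$ and
\[
v(\fa)\leq\tfrac14v(z^4)+\tfrac23v(f)+\tfrac1{12}v(g)=v(z)+\tfrac{17}4v(t)+\tfrac23v(f_0).
\]
Thus $H^0(Y,\omega_Y)=\omega_R$. The normalization of $R$ then acts on $\omega_R$, so $R$ is normal, and it is pseudo-rational.

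Now let $\eta$ be the residue of $t^4z\Theta_0/h$, considered over $\Gm^2\times\Af^2_{t,z}$. Averaging the values of $z^4,f,g$ with the weights $\frac14,\frac{17}{24},\frac1{24}$ gives
\[
a(v)+v(t^4z)-v(\fa)\geq a(v)-\tfrac{17}{24}v(f_0),
\]
with equality exactly when $4v(z)=11v(t)$ and $v(f_0)=6v(t)$. We have $\frac7{10}<\frac{17}{24}<1$, and $v(\fa)=0$ if $v(t)=0$ or $v(z)=0$. As in the proof of Theorem \ref{Main}, it follows that $\eta$ has a pole, and that all its poles lie over $(P,0,0)$. By Lemma \ref{Polar}, $H^2(Y,\OO_Y)\neq0$.
\end{example}

\begin{remark}
We do not know whether a strongly $F$-regular ring that admits a resolution must have rational singularities. For odd $p$, we also do not know the least dimension in which an example as in Theorem \ref{Main} exists.
\end{remark}

\begin{thebibliography}{KTTWYY}

\bibitem[AS]{AS} A.~Adolphson and S.~Sperber, \emph{$A$-hypergeometric series and the Hasse--Witt matrix of a hypersurface}, Finite Fields Appl. 41 (2016).

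\bibitem[Bau]{Bau} J.~Baudin, \emph{A Grauert--Riemenschneider vanishing theorem for Witt canonical sheaves}, preprint, 2025.

\bibitem[BKR]{BKR} J.~Baudin, T.~Kawakami, and L.~R\"osler, \emph{On Grauert--Riemenschneider vanishing for Cohen--Macaulay schemes of klt type}, preprint, 2025.

\bibitem[BE]{BE} M.~Blickle and H.~Esnault, \emph{Rational singularities and rational points}, Pure Appl. Math. Q. 4 (2008).

\bibitem[CT]{CT} P.~Cascini and H.~Tanaka, \emph{Smooth rational surfaces violating Kawamata--Viehweg vanishing}, Eur. J. Math. 4 (2018).

\bibitem[CR]{CR} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011).

\bibitem[CP]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).

\bibitem[CLS]{CLS} D.~Cox, J.~Little, and H.~Schenck, \emph{Toric varieties}, Amer. Math. Soc., 2011.

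\bibitem[DN]{DN} A.~De Stefani and L.~N\'u\~nez-Betancourt, \emph{A sufficient condition for strong $F$-regularity}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem[Elk]{Elk} R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978).

\bibitem[Fed]{Fed} R.~Fedder, \emph{$F$-purity and rational singularity}, Trans. Amer. Math. Soc. 278 (1983).

\bibitem[FW]{FW} R.~Fedder and K.-i.~Watanabe, \emph{A characterization of $F$-regularity in terms of $F$-purity}, in Commutative algebra (Berkeley, 1987), Springer, 1989.

\bibitem[Har]{Har} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).

\bibitem[HH]{HH} M.~Hochster and C.~Huneke, \emph{$F$-regularity, test elements, and smooth base change}, Trans. Amer. Math. Soc. 346 (1994).

\bibitem[KTTWYY]{KTTWYY} T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko, and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry}, arXiv:2208.08016.

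\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kho]{Kho} A.~G.~Khovanskii, \emph{Newton polyhedra and toroidal varieties}, Funct. Anal. Appl. 11 (1977).

\bibitem[Kov]{Kov} S.~J.~Kov\'acs, \emph{Rational singularities}, arXiv:1703.02269.

\bibitem[LT]{LT} J.~Lipman and B.~Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981).

\bibitem[MS]{MS} V.~B.~Mehta and V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. 1 (1997).

\bibitem[SS]{SS} K.~Schwede and A.~Simpson, \emph{$F$-injectivity does not deform}, arXiv:2608.15470.

\bibitem[ST]{ST} K.~Schwede and K.~Tucker, \emph{A survey of test ideals}, in Progress in commutative algebra 2, de Gruyter, 2012.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

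\bibitem[Sin]{Sin} A.~K.~Singh, \emph{$F$-regularity does not deform}, Amer. J. Math. 121 (1999).

\bibitem[Smi]{Smi} K.~E.~Smith, \emph{$F$-rational rings have rational singularities}, Amer. J. Math. 119 (1997).

\bibitem[Tan]{Tan} H.~Tanaka, \emph{Vanishing theorems of Kodaira type for Witt canonical sheaves}, Selecta Math. 28 (2022).

\bibitem[V\'el]{Vel} J.~D.~V\'elez, \emph{Openness of the $F$-rational locus and smooth base change}, J. Algebra 172 (1995).

\end{thebibliography}

\end{document}
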